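# Injective surfaces in cubulated hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a torsion-free one-ended cubulated hyperbolic group whose boundary has the disjoint arcs property, for instance a Menger curve or a sphere of dimension at least three. Then every null-homologous rational chain in $G$ bounds a $\pi_1$-injective quasiconvex admissible surface, in any prescribed relative homology class. In particular, $H_2(G;\mathbb Q)$ is spanned by quasiconvex surface subgroups. Furthermore, every element of $G$ has a power in such a subgroup.

## 1 Introduction

A null-homologous loop bounds many surfaces. Its *stable commutator length* (scl) is the infimum of $-\chi(S)/2n$ over surfaces $S$, without disks or spheres, whose boundary wraps $n$ times around the loop. The Gromov–Thurston norm is the corresponding invariant of a class in $H_2$. A surface attaining either infimum is *extremal*. One reason to compute these invariants is that extremal surfaces are $\pi_1$-injective, so they turn a homological hypothesis into a subgroup.

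Extremal surfaces are hard to find. Calegari constructed them in free groups [C2] and in graphs of free groups with cyclic edge groups [C1]. Chen [Ch] computed scl in many other graphs of groups by solving gluing equations asymptotically, and showed that the infimum need not be attained even when it is rational.

One can ask for injectivity directly. In a hyperbolic group, is every rational two-dimensional homology class, absolute or relative to a collection of loops, represented by a $\pi_1$-injective surface? This is the homological form of Gromov's question on surface subgroups. Liu and Markovic [LM] answered it for closed hyperbolic $3$-manifolds, using the mixing of the frame flow.

We give a positive answer for cubulated hyperbolic groups of any dimension, provided that paths in the boundary can be put in general position. We minimize complexity among invariant *random* surfaces, where limits exist, and then return to compact surfaces at a small cost that can be absorbed.

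### 1.1 Statement of results

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. A metric space has the *disjoint arcs property* if any two paths can be uniformly approximated by paths with disjoint images. Menger compacta of positive dimension have this property [Be], as do spheres of dimension at least three.

Throughout, **$G$ is a torsion-free one-ended cubulated hyperbolic group, and $\partial G$ has the disjoint arcs property.** Examples include:

1. random groups at density less than $1/6$ [OW, DGP];
2. hyperbolic free-by-cyclic groups $F_n\rtimes\mathbb Z$ with Menger curve boundary [HW1, KK];
3. fundamental groups of closed arithmetic hyperbolic manifolds of simplest type [BHW], and of Gromov–Thurston manifolds [Gi], in dimension at least four.

If a hyperbolic group has one-dimensional boundary and does not split over a virtually cyclic subgroup, then its boundary is either planar or a Menger curve [KK].

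A map from a compact surface to $BG$ is *quasiconvex* if, on each component, it is $\pi_1$-injective with quasiconvex image. Our main result is the following; see Subsection 2.1 for the terminology.

**Theorem 8.2** (injective surfaces). *Let $c=\sum r_ig_i$ be a null-homologous chain with $r_i\in\mathbb Q_{>0}$ and $g_i\ne1$. Every relative rational homology class with boundary $c$ has a positive multiple represented by a quasiconvex admissible surface.*

**Corollary 8.3** (homology). *Every class in $H_2(G;\mathbb Q)$ has a positive multiple represented by a closed oriented quasiconvex surface. This remains true if $G$ has torsion.*

The surfaces may be disconnected. We do not claim that they are extremal in $G$, but each component is extremal in a finite index subgroup (Remark 8.4).

The construction also controls where the surfaces lie.

**Theorem 8.5** (ubiquity). *Every element of $G$ has a nonzero power in a quasiconvex closed surface subgroup. Every continuum in $\partial G$ is a Hausdorff limit of limit sets of such subgroups.*

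### 1.2 Comparison with previous results

Injective surfaces with prescribed boundary or homology class were known in the following cases.

1. Null-homologous chains in free groups, by Calegari [C2].
2. Classes in $H_2$ of hyperbolic graphs of free groups with cyclic edge groups, by Calegari [C1].
3. Reduced chains in Baumslag–Solitar groups satisfying an explicit criterion, by Chen [Ch].
4. Absolute and relative classes in closed hyperbolic $3$-manifolds, by Liu–Markovic [LM], building on Kahn–Markovic [KM1, KM2].

None of these groups satisfies our hypotheses, so our results complement these. Surface subgroups without a prescribed homology class were found in random groups by Calegari–Walker [CW], and in one-ended hyperbolic graphs of free groups with cyclic edge groups by Wilton [W1]. We use the main technical theorem of [W1].

Several ideas are borrowed. Wilton [W2] obtains one-ended subgroups by cutting a finite cover along sparse hyperplanes. Detours at all scales in a boundary appear in [M, MS]. The approximation of invariant random trees by finite graphs is due to Bowen [Bo] and Elek [E]. Expressing a homology class through well-behaved pairs of pants follows [KM2, LM].

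### 1.3 Organization of the paper

Section 2 contains background. In Section 3 we introduce surfaces whose boundary components are marked as *plugs* or *sockets*, and show that gluing plugs to sockets preserves injectivity. Any homology class can be cut into pants with plugs. The difficulty is to produce sockets without creating too many new plugs.

This occupies Sections 4 to 7. In Section 4 we find a one-ended subgroup in which a given loop can serve as a socket. In Section 5 we bound the lifts of this loop by a simply connected random surface. In Section 6 we cut that surface along random hyperplanes and approximate it by a free subgroup, with a small extra boundary. In Section 7 we convert the extra boundary into plugs of finitely many types and sum a geometric series. The main theorems follow in Section 8.

## 2 Background

### 2.1 Admissible surfaces

Let $g_1,\dots,g_m$ be distinct nontrivial elements, represented by loops $\underline g\colon\sqcup S^1\to BG$. Write $H_2(G,\underline g)$ for the relative homology of this map. It contains $H_2(G)$ as the kernel of the boundary map to $H_1(\sqcup S^1)$.

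An *admissible surface* for $c=\sum r_ig_i$ is a compact oriented surface mapping to $BG$ whose boundary components cover these loops, preserving orientation, with total degree $nr_i$ over $g_i$ for some $n>0$. It determines a class in $H_2(G,\underline g)$.

### 2.2 Cube complexes

Fix a CAT(0) cube complex $X$ of dimension $\nu$ on which $G$ acts freely and cocompactly. We use the combinatorial metric $d$, and $O(1)$ denotes a bound depending only on $X$. We need the following facts.

- **(C1)** After subdivision, every $\gamma\neq1$ translates along a combinatorial geodesic, called an *axis* [H2].
- **(C2)** Convex subcomplexes have the Helly property and admit nearest point projections, called *gates*. If $V$ is convex, so is its $R$-th cubical neighborhood $V^{+R}$.
- **(C3)** The convex hull of a set lies within $O(1)$ of the union of the geodesics between its points. A quasiconvex subgroup acts cocompactly on a convex subcomplex containing any given bounded set [H1, SW].
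- **(C4)** A convex subcomplex crossed by $s$ hyperplanes has at most $(s+1)^\nu$ vertices. This is the Sauer–Shelah lemma, since a shattered set of hyperplanes is pairwise crossing.
- **(C5)** Quasiconvex subgroups are separable and are virtual retracts [A, HW2]. Hence, given a quasiconvex subgroup $L$, a vertex $o$ and a number $N$, some finite index subgroup $G'\ge L$ satisfies $d(Lo,gLo)>N$ for all $g\in G'\setminus L$.

### 2.3 Boundaries

We write $(\cdot|\cdot)_x$ for Gromov products, $\varrho$ for a visual metric, $\Lambda$ for limit sets, and $\gamma^\pm$ for the fixed points of $\gamma$. The pairs $(\gamma^+,\gamma^-)$ are dense in $\partial G\times\partial G$.

The boundary of a one-ended hyperbolic group is linearly connected: any two points are joined by an arc of diameter at most a constant times their distance [BK].

The disjoint arcs property excludes local cut points. So a connected open subset of $\partial G$ stays connected after removing a closed discrete subset. Moreover, by [M] there is $L\geq 2$ such that

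$$\text{points at distance } r \text{ from } \xi \text{ are joined by paths in } \{\eta: r/L\le\varrho(\xi,\eta)\le 2Lr\}. \tag{2.1}$$

A *tube* around $\gamma\ne1$ is a nonempty connected open $\gamma$-invariant subset of $\partial G\setminus\{\gamma^\pm\}$. Every tube contains a *periodic path*, that is, a path $\alpha$ defined on $\mathbb R$ with $\alpha(t+1)=\gamma\alpha(t)$. Its two tails converge to $\gamma^\pm$.

**Lemma 2.1.** *Let $\ell$ be an axis of $\gamma$. Let $E,E'\subset X\cup\partial G$ be closed and $\gamma$-invariant, with $E\cap E'\cap\partial G\subset\{\gamma^\pm\}$. Then all geodesics from $E$ to $E'$ pass within a bounded distance of $\ell$. If $E,E'\subset\partial G$, there is $c>0$ with $\varrho(\xi,E')\ge c\,\varrho(\xi,\{\gamma^\pm\})$ for all $\xi\in E$.*

*Proof.* Suppose such geodesics get arbitrarily far from $\ell$. Translate them by powers of $\gamma$ so that their projections to $\ell$ stay bounded. Along a subsequence both endpoints converge to one point of $\partial G\setminus\{\gamma^\pm\}$, a contradiction.

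If the geodesic from $\xi$ to $\eta$ passes near $\ell$, then $(\xi|\eta)_o$ is at most $\max_\pm(\xi|\gamma^\pm)_o$ plus a constant. This gives the second assertion. ∎

**Lemma 2.2.** *Finitely many periodic paths $\alpha_i$, for elements $\delta_i$, can be perturbed so that the translates $g\alpha_i$, over all $i$ and $g\in G/\langle\delta_i\rangle$, are embedded and pairwise disjoint.*

*Proof.* Avoiding a given fixed point of a nontrivial element is an open dense condition. So is $g\alpha_i(I)\cap\alpha_j(J)=\emptyset$, for given $g$ and short closed intervals $I,J$, provided $I$ and $J$ are disjoint modulo $\mathbb Z$ when $i=j$. Here density follows from the disjoint arcs property and local path connectivity. Apply the Baire category theorem. ∎

### 2.4 Invariant random objects

Suppose $H$ acts freely and cocompactly on a complex $Y$. We consider random locally finite collections of cells lying over $Y$, with $H$-invariant law. The *mass* of such a collection is the expected number of its members over a fundamental domain.

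By the mass transport principle [AL], masses may be computed by redistributing within finite pieces. In particular, the alternating sum $\chi$ of the masses of the cells of a random surface does not change under subdivision of finite mass. If all components are noncompact then $\chi\le0$, because the $\ell^2$-Betti numbers in degrees $0$ and $2$ vanish [Ga].

We freely add independent random labels to make invariant choices. For example, a random graph of bounded degree has an invariant maximal independent set and an invariant finite proper coloring.

## 3 Blocks and gluing

**Definition 3.1.** A *type* is a triple $\tau=(\gamma,\Omega,\Omega^+)$, where $\Omega,\Omega^+$ are tubes around $\gamma$ and $\overline\Omega\subset\Omega^+\cup\{\gamma^\pm\}$. Put $Z_\tau=\partial G\setminus\Omega$.

**Definition 3.2.** A *block* is a connected quasiconvex surface $S\to BG$, some of whose boundary components are marked as *plugs* or *sockets*.

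Each marked component has a type $\tau=(\gamma,\Omega,\Omega^+)$ and covers the loop $\gamma$ with some *degree* $k\ge1$. Each of its lifts to $\widetilde S$ thus determines a coset $g\langle\gamma\rangle$ and has stabilizer $\langle g\gamma^kg^{-1}\rangle$. The *region* of the lift is $g\Omega^+$ for a plug and $gZ_\tau$ for a socket.

We require that distinct marked boundary lines of $\widetilde S$ have disjoint regions. We also require that either $\chi(S)<0$ or $S$ is an annulus with two plugs of degree one.

In an oriented block each marked component has a sign. A finite family of oriented blocks with positive rational weights is *balanced* if, for every type, the weighted total degree of sockets of each sign equals that of plugs of the opposite sign.

**Lemma 3.3** (gluing). *Given a balanced family, finite covers of the blocks, with total degrees proportional to the weights, can be glued along all marked components to form an oriented quasiconvex surface.*

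*Proof.* For a sufficiently divisible $N$, each block has a finite cover in which all marked components have degree $N$. When $\chi<0$, take a manifold cover of a hyperbolic orbifold obtained by coning off these components. After taking copies, we can glue each plug to a socket of the same type and opposite sign, compatibly with the covering maps.

Consider a component of the result and its Bass–Serre tree. An oriented edge $e$ has a region $Z(e)$ coming from the block at its origin, and $Z(e)\cup Z(\bar e)=\partial G$. If $e'$ follows $e$ without backtracking, then
$$Z(e')\subset\partial G\setminus Z(\bar e)\subset Z(e).$$
The first inclusion is strict if the block between $e$ and $e'$ has $\chi<0$, since that block has further regions. Every edge has such a block at one end. So a hyperbolic element maps some region properly into itself, and is nontrivial in $G$. The vertex groups inject, hence the component is $\pi_1$-injective.

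The same inclusions show that at an edge with data $g,\tau$, the limit sets of all blocks on one side lie in $g\overline\Omega$, and those on the other side lie outside $g\Omega^+$. By Lemma 2.1, a geodesic joining limit points of two blocks passes uniformly close to the axis of each edge separating them. Consecutive axes lie near the hull of one block. So the geodesic stays uniformly near the union of these hulls, on which the group acts coboundedly. This proves quasiconvexity. ∎

The next lemma is Klein's combination theorem with some bookkeeping. We call the elements $t_j$ *handles*.

**Lemma 3.4** (handles). *Let $Q_0\le G$ be quasiconvex. Suppose we are given finitely many $t_j\in G$, open sets $D_j^\pm\subset\partial G\setminus\Lambda Q_0$, and compact sets $B_j^\pm\subset D_j^\pm$. Assume that all the sets $qD_j^\pm$ with $q\in Q_0$ are pairwise disjoint, and that $t_j(\partial G\setminus B_j^-)\subset B_j^+$.*

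*Let $\mathcal R$ be a $Q_0$-invariant family of disjoint sets. Assume that $D_j^+\cup D_j^-$ meets at most one member $Z_j$ of $\mathcal R$, and that this member is $t_j$-invariant and meets no other $qD_i^\pm$. Then:*

1. *$Q=\langle Q_0,t_1,t_2,\dots\rangle$ is quasiconvex and equals $Q_0*\langle t_1\rangle*\langle t_2\rangle*\cdots$.*
2. *The $Q$-translates of members of $\mathcal R$ are pairwise disjoint, apart from the coincidences forced by $Q_0$ and by $t_jZ_j=Z_j$.*
3. *$\Lambda Q\setminus\Lambda Q_0$ and all translates not in $\mathcal R$ lie in $\bigcup qB_j^\pm$.*
4. *$D_j^+\cap t_jD_j^-$ misses $\Lambda Q$ and all translates other than $Z_j$.*

*Proof.* Write a new translate as $wZ$, where $Z\in\mathcal R$ and the reduced word $w$ ends in $t_i^{\pm1}$ with $Z\ne Z_i$. If $w$ begins with $qt_j^{\pm1}$, induction on length gives $wZ\subset qB_j^\pm\setminus qZ_j$. Likewise, $w$ sends any point outside all the sets $qD_i^\pm$ into $qB_j^\pm$.

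This proves the free product decomposition, (2) and (3). It also proves (4), since a reduced word cannot begin with $t_jt_j^{-1}$. Quasiconvexity follows as in Lemma 3.3, because geodesics from $B_j^\pm$ to the complement of $D_j^\pm$ meet a fixed bounded set; compare [Gt]. ∎

**Lemma 3.5** (plugs). *Given finitely many elements $\delta_i$ with tubes $O_i$, there are types $(\delta_i,\Omega_i,\Omega_i^+)$ with $\Omega_i^+\subset O_i$ and the following property. If $g\delta_i^\pm\notin hO_j$ and $h\delta_j^\pm\notin gO_i$, then $g\Omega_i^+$ and $h\Omega_j^+$ are disjoint, unless $i=j$ and $g\langle\delta_i\rangle=h\langle\delta_i\rangle$.*

*Proof.* Choose $\alpha_i\subset O_i$ as in Lemma 2.2, and compact neighborhoods $K_i\subset O_i$ of $\alpha_i[0,1]$. We may assume $h=1$.

Only finitely many $g$ satisfy the hypothesis and have $gK_i\cap K_j\ne\emptyset$. Otherwise a sequence of them has an attracting point $a$ and a repelling point $b$. One of $g\delta_i^\pm$ converges to $a$, so $a\notin O_j$, and similarly $b\notin O_i$. Then $gK_i$ converges to $a\notin K_j$, a contradiction.

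Let $\Omega_i$ and $\Omega_i^+$ be the $\langle\delta_i\rangle$-orbits of nested connected neighborhoods of $\alpha_i[0,1]$, small enough for these finitely many $g$. ∎

## 4 One-ended subgroups in tubes

**Proposition 4.1.** *Let $\Omega$ be a tube around $\gamma$, let $\ell$ be an axis, and put $Z=\partial G\setminus\Omega$. There is a one-ended quasiconvex subgroup $H\ni\gamma$ with $\Lambda H\subset\Omega\cup\{\gamma^\pm\}$, such that $h\ell\cap\ell=\emptyset$ and $hZ\cap Z=\emptyset$ for all $h\in H\setminus\langle\gamma\rangle$.*

We will cut $X$ along hyperplanes, and show that a path from $\gamma^-$ to $\gamma^+$ survives.

**Lemma 4.2.** *For every $m$ and $\eta>0$ there is $K$ with the following property. Let $\alpha$ be a path in $\partial G$ with endpoint set $E$. Consider a family of closed balls $B(x,r)$, divided into $m$ classes, with $\varrho(x,E)\ge Kr$. Suppose that distinct balls of one class with $r/K\le r'\le r$ satisfy $\varrho(x,x')\ge Kr$. Then some path $\alpha'$ misses all the balls and satisfies $\varrho(\alpha(t),\alpha'(t))\le\eta\,\varrho(\alpha(t),E)$.*

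*Proof.* Put $\theta=1/(7L^2)$, with $L$ from (2.1). Assign a ball of class $i$ and radius $r$ to the largest integer $n\equiv i\pmod m$ with $r<\theta^n/2L$. Then $\theta^n\le2L\theta^{-m}r$. By taking $K$ large, we may assume that the centers assigned to $n$ are at distance at least $M\theta^n$ from each other and from $E$, with $M$ as large as we like.

Treat the integers $n$ in increasing order. For each center $x$ assigned to $n$, consider the maximal parameter intervals that the current path spends in the open ball of radius $\theta^n$ about $x$. Finitely many of them reach $B(x,\theta^n/2)$. Replace those using (2.1).

This moves points by at most $3L\theta^n$ and leaves the path at distance at least $\theta^n/L$ from these centers. All later steps together move it by at most $\theta^n/2L$. So the paths converge to a path $\alpha'$ missing every ball. A point first moved at step $n$ is at distance at least $(M-1)\theta^n$ from $E$, and moves by at most $4L\theta^n$ in total. ∎

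*Proof of Proposition 4.1.* Fix $o\in\ell$ and a periodic path $\alpha\subset\Omega$. Fix a $\gamma$-invariant neighborhood $F\subset\Omega$ of $\alpha$ that is closed in $\partial G\setminus\{\gamma^\pm\}$.

*Step 1: half-spaces.* Given $\xi\in\partial G$, consider the half-spaces $\mathfrak h$ successively entered by a ray from $o$ to $\xi$. Their limit sets shrink to $\xi$. Only finitely many have $\xi\in\Lambda(X\setminus\mathfrak h)$, since for each of those a tail of the ray stays within $O(1)$ of the bounding hyperplane.

By cocompactness we can therefore choose half-spaces $\mathfrak h_1,\dots,\mathfrak h_m$, bounded by hyperplanes $W_i$, with two properties.

- The $\langle\gamma\rangle$-translates of the open sets $\partial G\setminus\Lambda(X\setminus\mathfrak h_i)$ cover the complement of $F\cup\{\gamma^\pm\}$.
- Each $\Lambda\mathfrak h_i$ has a closed neighborhood $E_i$ whose $\langle\gamma\rangle$-translates are pairwise disjoint and miss $\alpha\cup\{\gamma^\pm\}$.

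The stabilizer of $\mathfrak h_i$ acts properly on the complement of $\Lambda\mathfrak h_i$. By residual finiteness it has a finite index subgroup $J_i$ whose nontrivial elements send $\partial G\setminus\operatorname{int}E_i$ into $\operatorname{int}E_i$. By Klein combination, $L_i=\langle\gamma\rangle*J_i$ is quasiconvex, and
$$g\Lambda\mathfrak h_i\subset\langle\gamma\rangle E_i\qquad\text{for all }g\in L_i.\tag{4.1}$$

*Step 2: cutting.* Let $N$ be large. By (C5), choose finite index subgroups $G_i\ge L_i$ in which distinct translates of $L_io$ are more than $N$ apart. Choose a finite index subgroup $G_0\le\bigcap G_i$ containing $\gamma$, with $d(\ell,h\ell)>N$ for $h\in G_0\setminus\langle\gamma\rangle$.

No hyperplane in $\bigcup G_iW_i$ crosses $\ell$, by (4.1) and the choice of $N$. Cut $X$ along all these hyperplanes, and let $X_0$ be the convex piece containing $\ell$. Its stabilizer $H_0$ in $G_0$ acts cocompactly on it and contains $\gamma$. Also $\Lambda H_0\subset F\cup\{\gamma^\pm\}$.

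*Step 3: a path survives.* Call the side of a cutting hyperplane that does not contain $o$ its *far side*. Consider a coset $gL_i\ne L_i$ in $G_i$, and let $p\in gL_io$ be nearest to $o$. Any ray from $o$ crossing a hyperplane of $gL_iW_i$ passes close to $p$. So the limit sets of all these far sides lie in one ball, whose radius is comparable to the visual scale of $p$. The constants do not depend on $N$.

For fixed $i$, the points $p$ are more than $N$ apart from each other and from $\langle\gamma\rangle o$. Hence for large $N$ the balls satisfy the hypotheses of Lemma 4.2, with $E=\{\gamma^\pm\}$.

By Lemma 2.1, if $\eta$ was chosen small then the resulting path $\alpha'$ still misses each $\langle\gamma\rangle E_i$. Thus $\alpha'$ misses the limit set of every far side. Rays from $o$ to points of $\alpha'$ therefore stay in $X_0$, and $\alpha'\subset\Lambda H_0$.

The component of $\Lambda H_0$ containing $\alpha'$ is the limit set of a one-ended free factor $H$ of $H_0$, and $H$ is its stabilizer. So $\gamma\in H$.

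*Step 4: disjointness.* By Lemma 2.1, geodesics from $F$ to $Z$ pass within some distance $b$ of $\ell$, independent of $N$. Suppose $\xi\in Z\cap hZ$ with $h\in H\setminus\langle\gamma\rangle$. Since $h\gamma^+\in F$ and $\gamma^+\in hF$, the geodesic from $h\gamma^+$ to $\xi$ passes within $b$ of $\ell$, and the one from $\gamma^+$ to $\xi$ passes within $b$ of $h\ell$. Tree approximation gives $d(\ell,h\ell)\le2b+O(1)$, which is false for large $N$. ∎

For Sections 5 and 6, fix such an $H$ and a convex subcomplex $Y\supset\ell$ on which it acts cocompactly. Let $\mathcal L$ be the set of $H$-translates of $\ell$.

## 5 Random surfaces

A *picture* on a surface is a locally finite system of curves in general position, with complementary regions labeled by vertices of $Y$. The labels on the two sides of an arc must span an edge, and the four labels at a crossing must span a square. Each curve is then labeled by a hyperplane, and crossing curves have crossing labels. The *area* is the number of crossings.

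Every closed edge path of length $n$ bounds a picture on a disk of area at most $In$, for a constant $I\ge1$. Call a disk *minimal* if it has least area for its boundary path. In a minimal disk, no two curves cross twice and no closed curve contains a crossing [S].

**Definition 5.1.** A *filling* is a picture on a possibly disconnected and nonorientable surface $\Sigma$ such that:

1. the boundary components read the lines of $\mathcal L$, each exactly once;
2. each region is a disk with finitely many sides, and each label occurs finitely often;
3. each component of $\Sigma$ has boundary.

We write $f\colon\Sigma^*\to Y$ for the dual square complex with its labeling.

Equivalently, take finitely many copies of each square of $Y$. Over each edge, pair up the sides of these squares together with the edge of a line, if there is one. Then discard the components that contain no line.

**Theorem 5.2.** *There is an $H$-invariant random filling of finite mass whose components are simply connected, in which no curve is closed and no two curves cross twice.*

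*Proof.* Since $Y$ is simply connected and one-ended, $H^1_c(Y;\mathbb F_2)=0$. Dually, every locally finite mod $2$ one-cycle bounds. So the locally finite mod $2$ chains with boundary $\sum_{\mathcal L}\ell$ form a coset of a compact group, and its Haar measure is $H$-invariant. Pairing sides at random gives an invariant random filling $\Sigma_0$ of finite mass.

Write $a(\Sigma)$ for the mass of crossings. For each $n$ consider the functional
$$\Phi_n=-\chi+\frac{a}{4In}\ \ge 0$$
on invariant random fillings of finite mass.

Let $\sigma$ be a finite set of crossings that spans a connected subgraph of the picture, and let $N(\sigma)$ be a regular neighborhood of that subgraph. Call $\sigma$ *good* if some boundary circle of $N(\sigma)$ bounds a minimal disk containing $N(\sigma)$, and *bad* otherwise. If $|\sigma|\le n$, such a disk has area at most $4In$. So goodness is a local property.

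*Step 1: near-minimizers have few bad sets.* Choose an invariant maximal disjoint family $\mathcal K$ of bad sets of size at most $n$. Remove their neighborhoods and keep only the components meeting $\partial\Sigma$. Let $D_j$ be the components of everything that was removed or discarded. Cap each new boundary circle with a minimal disk, of area at most $4In$.

If $D_j$ is not a disk, its contribution to $\chi$ was nonpositive, and each of its caps contributes $1$. This pays for the area of the caps in $\Phi_n$.

If $D_j$ is a disk, it was not minimal, because the members of $\mathcal K$ are bad. Replacing it leaves $\chi$ unchanged and saves at least the fraction $1/(4In+1)$ of its area.

So $\Phi_n$ drops by at least $c_n$ times the mass of $\mathcal K$, for a constant $c_n>0$.

The new regions are compact but need not be disks. Compress each such region along circles parallel to its boundary, and again discard components without boundary. By the same count, this increases neither $-\chi$ nor $a$. The result is a filling.

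Thus $\mathcal K$ has small mass whenever $\Phi_n(\Sigma)$ is near its infimum. Each member of $\mathcal K$ meets boundedly many connected sets of size at most $n$. We can therefore choose $\Sigma_n$ so that its bad sets of size at most $n$ have mass at most $1/n$, and $\Phi_n(\Sigma_n)\le\Phi_n(\Sigma_0)+1$. In particular $\chi(\Sigma_n)$ is bounded.

*Step 2: the area is bounded.* Suppose $a(\Sigma_n)\to\infty$ along a subsequence. Root the picture at a crossing sampled according to mass, and take a local weak limit. The boundary has fixed mass, so the limit is an infinite $4$-regular unimodular random map $M$ in which every finite connected set is good. In particular $M$ is simply connected.

Its mean curvature is $2\pi$ times
$$\mathbb E\Big[\sum_{\text{corners at the root}}\frac1{\deg(\text{face})}-1\Big]=\lim\frac{\chi(\Sigma_n)}{a(\Sigma_n)}=0.$$
By [AHNR, Theorem 1], an infinite simply connected unimodular map with finite mean degree and zero mean curvature is hyperfinite. Hence $M$ has finite connected vertex sets $\sigma$ with $|\partial\sigma|/|\sigma|$ arbitrarily small, where $\partial\sigma$ is the edge boundary. But goodness gives $|\sigma|\le I|\partial\sigma|$, a contradiction.

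*Step 3: the limit.* Since the masses are bounded, the numbers of squares over each square of $Y$ are tight. Order these squares at random, and pass to a weak limit of the squares and their pairings. This is an invariant random filling, of finite mass by Fatou's lemma. All its finite connected sets of crossings are good, which gives the stated properties. ∎

Fix this filling $\Sigma$. Each curve separates its component. By the usual innermost bigon argument, a geodesic of $\Sigma^*$ crosses exactly the curves that separate its endpoints, once each. Hence cutting $\Sigma^*$ along any set of curves leaves convex, simply connected pieces.

## 6 Approximation by free subgroups

Chains in this section have coefficients in $\mathbb F_2$. Fix $R\ge1$ and write $V^+=V^{+R}$.

**Theorem 6.1.** *For every $\epsilon>0$ there are a free quasiconvex subgroup $Q\le H$, a $Q$-cocompact convex subcomplex $V\subset Y$, and a $Q$-invariant $2$-chain $z$ in $V^+$ with $\partial z=s+c$, where $s$ and $c$ are $Q$-invariant and:*

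1. *$s$ is the sum of the intersections of $V^+$ with some lines of $\mathcal L$;*
2. *every vertex $y$ of $c$ satisfies $R\le d(y,V)\le\nu R$;*
3. *the numbers of edges satisfy $|c/Q|<\epsilon\,|s/Q|$.*

The components of $\Sigma$ may be distorted in $Y$, like the fiber of a fibered $3$-manifold. We first show that sparse random cuts remove this distortion.

### 6.1 Random cuts

Mark each hyperplane of $Y$ with probability $p$, independently of the others and of $\Sigma$. The marked hyperplanes cut $Y$ into convex *chambers* $C$. A *sheet* is a component $A$ of $f^{-1}(C^+)$, considered together with $C$. Sheets are convex in $\Sigma^*$. Each vertex lies in at most $K$ sheets, where $K$ denotes a constant depending only on $Y$ and $R$.

Say that a set of hyperplanes *survives* if its members all cross a common $C^+$.

**Lemma 6.2.** *A fixed set of $k$ hyperplanes survives with probability at most $(1-p)^{(k/K)^{1/\nu}-1}$.*

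*Proof.* Let $N_1,\dots,N_k$ be the $R$-th cubical neighborhoods of their carriers. Survival implies that one chamber meets every $N_i$.

Let $D$ be a minimal finite convex subcomplex meeting every $N_i$. It has at least $k/K$ vertices, so by (C4) it is crossed by at least $(k/K)^{1/\nu}-1$ hyperplanes. By minimality and the Helly property, each of these separates two of the $N_i$. So none of them can be marked. ∎

A ray in a curve crosses curves with infinitely many labels, since $f$ is proper. Thus almost surely every curve meets every sheet in a finite arc.

Let $\lambda(u,v)$ be the number of distinct labels of curves separating the vertices $u,v$ of $\Sigma^*$. Two vertices of a sheet form an *$r$-distorted pair* if
$$d(fu,fv)\le18r\quad\text{and}\quad\lambda(u,v)\ge r^{2\nu}.$$

**Lemma 6.3.** *There is $r_0$ with the following property. Let $\sigma$ be a geodesic in a sheet, and let $x$ lie on a geodesic of $Y$ joining the ends of $f\sigma$. If $d(x,f\sigma)\ge r_0$, then for some integer $r\ge d(x,f\sigma)$ there is an $r$-distorted pair on $\sigma$ lying over $B(x,12r)$.*

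*Proof.* Choose $x'$ on the geodesic of $Y$ to maximize $d(x',f\sigma)-d(x,x')/3$. Put $r=d(x',f\sigma)$, so that $d(x,x')\le3r$. Move a distance $6r$ along the geodesic in each direction from $x'$, stopping at an end if necessary. The two points reached are within $3r$ of $f\sigma$. Let $u,v\in\sigma$ have images nearest to them.

Then $fu,fv\in B(x',9r)$, and $x'$ is within $O(1)$ of a geodesic from $fu$ to $fv$. By (C4), the image of the part of $\sigma$ between $u$ and $v$ has at most $(\lambda(u,v)+1)^\nu$ vertices. A geodesic lies within logarithmic distance of any path with the same ends. So $r\le O(1)\log(\lambda(u,v)+2)$, which forces $\lambda(u,v)\ge r^{2\nu}$ for large $r$. ∎

The fibers of $f$ are only known to have finite first moment, so we cannot take a union bound over pairs. We reduce to single vertices as follows.

Choose a root in each component of $\Sigma^*$, independently of the marking. The curves separating a vertex $u$ from its root are ordered by nesting, starting from $u$. At most $\nu$ of them cross pairwise, so by Dilworth's theorem they form at most $\nu$ chains. In each chain take the first $\lceil r^{2\nu}/2\nu\rceil$ distinct labels, if there are that many. Call $u$ *$r$-suspect* if one of these sets of labels survives.

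**Lemma 6.4.** *Every $r$-distorted pair has an $r$-suspect member. For every $o\in Y$ and $\kappa\geq 0$, the number of $r$-suspect vertices over $B(o,18r+\kappa)$, summed over $r$, has finite expectation.*

*Proof.* Each curve separating $u$ from $v$ separates one of them from the root. So we may assume that half of the labels occur on curves separating $u$ from both $v$ and the root. These curves form an initial segment of each chain of $u$, and they all cross the sheet. Hence $u$ is $r$-suspect.

Given $\Sigma$, Lemma 6.2 shows that a vertex is $r$-suspect with probability at most $e^{-c'r^2}$ for large $r$, with $c'>0$. The expected number of vertices over $B(o,18r+\kappa)$ grows at most exponentially in $r$. ∎

### 6.2 Tiles

For each $n\ge r_0$, call a vertex $u$ of a sheet $A$ *$n$-bad* if one of the following holds.

- **(a)** It belongs to an $r$-distorted pair in $A$ with $r\ge n$.
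- **(b)** Some $v\in A$ has $d(fu,fv)\le2n+1$ and is more than $D_n$ away from $u$ in $A$.
- **(c)** Its degree in $A$, or the length in $A$ of a curve adjacent to it, exceeds $D_n$.

Choose $D_n$ so large that (b) or (c) occurs over a given vertex of $Y$ with probability at most $2^{-n}$.

Cut each sheet along all curves adjacent to $n$-bad vertices, and discard these vertices, which are now isolated. The remaining pieces are the *tiles*. By Lemma 6.4, the Borel–Cantelli lemma and the finiteness of curves in sheets, almost surely
$$\text{each finite part of a sheet lies in one tile for all large } n.\tag{6.1}$$
By Lemma 6.3, (a) and (b), the map $f$ is a quasi-isometric embedding on each tile, with constants depending only on $n$.

For a tile $P$ in a sheet $A$ over $C^+$, let $V_P$ be the convex hull of the gates of $f(P)$ in $C$. Then $f(P)\subset V_P^+\subset C^+$. Let $z_P$ be the sum of the images of all squares of $A$ that map into $V_P^+$. Let $s_P$ be the sum of the edges in $V_P^+$ that come from edges of $A$ along $\partial\Sigma$. Put $c_P=\partial z_P+s_P$.

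Lines meet convex sets in connected sets, so $s_P$ satisfies (1) of Theorem 6.1. Every edge of $c_P$ is the image of an edge of $A$ lying in a square of $\Sigma^*$ that does not map into $V_P^+$. This gives (2).

**Lemma 6.5.** *As $n\to\infty$, the total mass of the edges of the chains $s_P$ has lower limit at least $1$. The total mass of the edges of the chains $c_P$ has upper limit at most $K'p$, with $K'$ independent of $p$.*

*Proof.* The first claim follows from (6.1) and Fatou's lemma.

Fix an edge $e$ at a vertex $o$ of $Y$. If $o\in V_P^+$, then by (C3) it is within a constant $\kappa$ of a geodesic between points of $f(P)$. Let $\Xi$ consist of the vertices over $B(o,r_0+\kappa)$, together with the $r$-suspect vertices over $B(o,18r+\kappa)$ for all $r$.

By Lemmas 6.3 and 6.4, every tile with $o\in V_P^+$ meets $\Xi$, and $|\Xi|$ is integrable. So the number of tiles with $e\in c_P$ is dominated by $K|\Xi|$, for all $n$.

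For large $n$, (6.1) shows that each sheet $A$ has at most one such tile, and that this tile contains all cells of $A$ over the cubes at $o$. Then $e\in c_P$ implies that $A$ has a vertex over $o$ and that some square at $e$ leaves $C^+$.

The latter requires a marked hyperplane within a bounded distance of $o$. That event is independent of $\Sigma$, and its probability is at most a constant times $p$. The number of sheets with a vertex over $o$ is at most $K|f^{-1}(o)|$. The second claim follows from the reverse Fatou lemma. ∎

### 6.3 Closing up

*Proof of Theorem 6.1.* Fix $p$ and then $n$ so that the ratio of the two masses in Lemma 6.5 is less than $\epsilon$.

Every square of a tile is at most $D_n$ squares away from a free edge. For each square choose at random an edge that is free or leads to a square closer to a free edge. Collapsing along these edges leaves a spanning tree $T_P$, and each removed edge is homotopic to a path of bounded length in it.

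So the trees $T_P$ have bounded degree, $f$ embeds them quasi-isometrically with uniform constants, and $V_P^+$ lies uniformly close to $f(T_P)$.

Let $M$ be large. Color the vertices of the trees with finitely many colors, so that vertices within distance $2M+2$ have different colors. The *state* of a vertex $w\in T_P$ is the $H$-orbit of its colored $M$-ball, with the map $f$ and the restriction of $(V_P,z_P,s_P)$ to $B(fw,M)$. The *star* of $w$ is its state together with the states of its neighbors. There are finitely many stars.

By mass transport, the masses of the stars satisfy linear equations with integer coefficients: edges from one state to another have the same mass as edges in the reverse direction. Choose a nearby nonnegative rational solution with the same support, and clear denominators. Take that many copies of each star and match their half-edges accordingly. This gives a finite graph mapping to $Y/H$.

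Adjacent states agree on their overlap, since colors identify vertices. So each $M$-ball in the universal cover $T$ of a component is the ball recorded by its state. For large $M$, the local-to-global principle for quasigeodesics shows that $T\to Y$ is a quasi-isometric embedding, with constants independent of $M$. Hence the fundamental group $Q$ of the component is a free quasiconvex subgroup of $H$.

Vertices of $T$ with nearby images are close in $T$. So for large $M$ the recorded data patch together to a $Q$-invariant triple $(V,z,s)$. The complex $V$ is connected and locally convex, hence convex. Properties (1) and (2) are local, so they persist.

Finally, share each edge of $s$ or $c$ equally among the tree vertices with nearest image. This expresses both edge counts as linear functions of the numbers of stars. If the rational solution is close enough to the masses, some component satisfies (3). ∎

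## 7 Absorbing the error

We now turn the lines of $s$ into sockets and the chain $c$ into plugs. The essential point is that the plugs come from a finite set of types that does not depend on $\epsilon$.

### 7.1 Scaffolds

**Definition 7.1.** Let $\tau=(\gamma,\Omega,\Omega^+)$ be a type, with a periodic path $\alpha\subset\Omega$. A *scaffold* for $\tau$ consists of a free quasiconvex subgroup $Q_0$ and the following equivariant data, each with finitely many orbits.

1. A family $\mathcal R$ of disjoint *regions* $hZ_\tau$. A region is *finished* if its stabilizer is a maximal cyclic subgroup $\langle h\gamma^kh^{-1}\rangle$ of $Q_0$, with $k\geq1$. All other regions have trivial stabilizer.
2. A graph $\Theta$ without loops, with a free $Q_0$-action and positive even degrees. The class of $\Theta/Q_0$ in $H_1(Q_0;\mathbb F_2)$ is the sum of the elements $h\gamma^kh^{-1}$ over the orbits of finished regions.
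3. For each vertex $v$, open sets $U_v\subset\widehat U_v\subset\partial G\setminus\Lambda Q_0$, where $U_v$ is nonempty, connected and disjoint from the regions.
4. A division of the edges into *short* and *long* ones. Two vertices $v,w$ are joined by at most one short edge, and only if $U_v\cap U_w\ne\emptyset$.
5. A bijection between long edges and unfinished regions. The long edge $v^-v^+$ of $hZ_\tau$ comes with elements $h_-=h$ and $h_+=h\gamma^k$, $k\ge0$. We require that $h\gamma^\pm\in\widehat U_{v^\pm}$ and that $U_{v^\pm}$ contains the corresponding tail of $h\alpha$.

The *weight* of the scaffold is the sum of the numbers $k$ over all orbits of regions. Its *size* is the number of edges of $\Theta/Q_0$.

Suppose elements $g_v\in G$ are chosen equivariantly. The *pattern* at $v$ is the translate by $g_v^{-1}$ of the following data:

- the regions meeting $\widehat U_v$;
- the list of vertices $w$ with $\widehat U_w\cap\widehat U_v\ne\emptyset$, each with $g_w$, $U_w$, $\widehat U_w$ and the elements $h_\pm$ attached at $w$.

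A family of scaffolds is *uniform* if the $g_v$ can be chosen so that the patterns are finite and only finitely many occur. We allow $\tau$ to vary in the family only if there are no long edges.

A weighted family of oriented blocks is *symmetric* if it is the orientation double cover of a family of blocks with all boundary components marked. Such a family has equal total degrees of the two signs for every kind of marking. Its relative rational homology class is zero.

We use the following theorem of Wilton [W1, Theorem E and the paragraph following it].

**Theorem** (Wilton). *Let $F$ be a noncyclic finitely generated free group that does not split freely relative to a finite collection of nontrivial loops. Then there is a compact surface mapping to $BF$ whose boundary covers all the loops with the same positive total degree. Each component is $\pi_1$-injective, and distinct boundary lines of its universal cover map to distinct lifts of the loops.*

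**Proposition 7.2.** *For every uniform family there is a finite set $\mathcal T$ of types with the following property. Each scaffold in the family, for a type $\tau$, yields a symmetric family of blocks such that:*

1. *all sockets have type $\tau$, and their total degree of each sign is at least the weight;*
2. *all plugs have types in $\mathcal T$, and their total degree of each sign is at most twice the size.*

*Proof.* If long edges occur, put $l=\gamma$ and $\mu=\alpha$. Otherwise fix any $l\ne1$ with a periodic path $\mu$. All choices below are equivariant and are made from finite lists, up to translation by the $g_v$.

*Step 1: handles.* Choose $k_v\in G$ so that $k_vl^\pm\in U_v$ and all these points are distinct. To do so, number the boundedly many vertices with the same pair $(g_v,U_v)$. Treat the finitely many numbered sets $g_v^{-1}U_v$ in turn. For each, put both fixed points in a small ball that misses the finitely many relevant translates of itself and of the earlier points.

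For a large $n$, we attach the handle $t_v=k_vl^nk_v^{-1}$ at each vertex. We attach the handle $t_e=h_+\gamma^nh_-^{-1}=h\gamma^{k+n}h^{-1}$ at each long edge. Every handle has the form $a_+l^na_-^{-1}$, and has two *ends* $a_\pm l^\pm$, each belonging to a vertex. Make the following choices in order.

- Choose neighborhoods $D^\pm$ of $l^\pm$ so that the sets $a_\pm D^\pm$ are pairwise disjoint, lie in the corresponding $\widehat U_v$, and meet no region except that of their own long edge.
- Choose $s_0$ so that $a_\pm\mu(\pm s)\in U_v\cap a_\pm D^\pm$ for all $s\ge s_0$.
- Choose base points $p_v\in U_v$ and paths in $U_v$ from $p_v$ to the points $a_\pm\mu(\pm s_0)$. For each short edge choose a path in $U_v\cup U_w$ from $p_v$ to $p_w$. All these paths should avoid all ends, which is possible since there are no local cut points.
- Choose compact neighborhoods $B^\pm\subset D^\pm$ of $l^\pm$ so that the sets $a_\pm B^\pm$ miss these paths.
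- Choose $n>2s_0$ with $l^n(\partial G\setminus B^-)\subset B^+$.

Lemma 3.4 gives a free quasiconvex group $Q$, generated by $Q_0$ and the handles. The $Q$-translates of the regions are disjoint, and each now has a maximal cyclic stabilizer. Call the generators of these stabilizers *socket curves*.

Call the following open sets, and their $Q$-translates, *safe*:
$$U_v\setminus\bigcup a_\pm B^\pm\qquad\text{and}\qquad a_+(D^+\cap l^nD^-),$$
where for a long edge the second set is intersected with $h\Omega$. By Lemma 3.4, safe sets miss $\Lambda Q$ and all regions. They contain the chosen paths and the paths $a_+\mu[s_0,n-s_0]$. Thus $p_v$ is joined to $t_vp_v$, and $p_{v^+}$ to $t_ep_{v^-}$, through safe sets.

*Step 2: plugs.* Let $Q_1$ be generated by $Q_0$ and the $t_e$. Form a $Q_1$-graph $\Theta'$ from $Q_1\times_{Q_0}\Theta$ by replacing each long edge $v^-v^+$ with an edge from $t_ev^-$ to $v^+$. By Definition 7.1(2),
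$$[\Theta'/Q_1]=\sum[\text{socket curves}]\quad\text{in }H_1(Q_1;\mathbb F_2),\tag{7.1}$$
where the sum is over conjugacy classes.

The elements $t_v$, for $v\in\Theta'$, freely generate a normal subgroup of $Q$ with complement $Q_1$. Let the *plug curves* be the conjugates of the $t_v$ and of the products $t_vt_w$ over edges $vw$ of $\Theta'$. Socket and plug curves generate maximal cyclic subgroups of $Q$, and distinct conjugacy classes of them have no conjugate powers.

Concatenating the paths of Step 1 gives a periodic path for each plug curve $\delta$. The safe sets containing it give a tube $O$ around $\delta$. Up to translation by $G$, only finitely many pairs $(\delta,O)$ occur in the whole family. Let $\mathcal T$ be the set of types that Lemma 3.5 assigns to them. The fixed points of the curves lie in $\Lambda Q$, so the resulting plug regions are pairwise disjoint. They also miss the socket regions.

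*Step 3: surfaces.* Take the Grushko decomposition of $Q$ relative to all socket and plug curves, and consider its Bass–Serre tree.

For an edge $vw$ of $\Theta'$, the elements $t_v$, $t_w$ and $t_vt_w$ are elliptic, so $t_v$ and $t_w$ fix the same vertex. Hence every plug curve, and the stabilizer of every component of $\Theta'$, lies in a conjugate of a noncyclic factor.

Suppose a socket curve lay in a cyclic factor. It would generate that factor and be the only curve in it. The homomorphism to $\mathbb F_2$ that is nonzero on this factor alone would then contradict (7.1).

So Wilton's theorem applies to every factor containing a curve. Distinct boundary lines receive distinct regions, so the components of the resulting surfaces are blocks. They have $\chi<0$, because distinct curves have distinct fixed points. Weight them so that each curve is covered once, and take orientation double covers. The degree bounds follow, since $\Theta/Q_0$ has no more vertices than edges. ∎

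### 7.2 Two uniform families

For vertices $x,y$, put $S(x,y)=\{\xi\in\partial G:(\xi|y)_x\ge R/2\}$. Let $\widehat S(x,y)$ be the interior of $\{\xi:(\xi|y)_x\ge R/4\}$.

Let $H$ be a one-ended subgroup acting cocompactly on a convex subcomplex $Y$, possibly $H=G$. Fix $R$ large in terms of $Y$. Then for $x,y\in Y$ with $R\le d(x,y)\le\nu R$ the following hold.

- **(S1)** $S(x,y)\cap\Lambda H$ lies in a continuum $\beta(x,y)\subset\widehat S(x,y)\cap\Lambda H$, which we choose equivariantly. This is linear connectivity.
- **(S2)** If $x',y'$ are within distance one of $x,y$, then $S(x,y)\cap S(x',y')$ contains infinitely many points of $\Lambda H$. Indeed, by cocompactness some ray in $Y$ from $x$ passes uniformly close to $y$.
- **(S3)** If $x$ is the gate of $y$ in a convex subcomplex $V$, then $(\xi|v)_x=O(1)$ for all $\xi\in\widehat S(x,y)$ and $v\in V$. This follows from $(y|v)_x=0$.

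By (S3), such a set $\widehat S(x,y)$ misses $\Lambda V$. If two of them meet, for the same $V$, then their gates are $O(1)$ apart.

**Lemma 7.3.** *There is one uniform family that contains a scaffold of weight one for every type.*

*Proof.* Take $H=G$. Given $\tau$, put $Q_0=\langle\gamma\rangle$, $\mathcal R=\{Z_\tau\}$, and $V=\ell^{+N}$ for an axis $\ell$ and a large $N$.

Consider the pairs $v=(x,y)$ such that $d(y,V)=R$, the gate of $y$ is $x$, and $S(x,y)$ meets $\alpha$. Let $U_v=\widehat U_v$ be the component of $\widehat S(x,y)$ containing $S(x,y)$. These sets cover $\alpha$. Geodesics between points of $\widehat S(x,y)$ stay at distance at least $N-O(1)$ from $\ell$. So $U_v\subset\Omega$ for large $N$, by Lemma 2.1.

The nerve of this cover contains a $\gamma$-periodic edge path. Its reduction mod $2$ gives $\Theta$. No region meets any $\widehat U_v$, and there are no long edges. By (S3), the patterns lie in a finite list independent of $\tau$. ∎

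**Lemma 7.4.** *For each type $\tau$ there is a uniform family of scaffolds for $\tau$ in which the ratio of size to weight is arbitrarily small.*

*Proof.* Take $H$ from Proposition 4.1, and take $Y$ and $R$ as above. For each $\epsilon$, let $Q_0,V,s,c$ be given by Theorem 6.1.

The regions are the sets $hZ_\tau$ for the lines $h\ell$ that contain an edge of $s$. By cocompactness, such a line either lies in $V^+$ and has nontrivial stabilizer, or meets $V^+$ in a finite segment. In the second case the ends of the segment are vertices of $c$, because $\partial s=\partial c$.

Let $\Theta$ have the edges of $c$ as short edges, and one long edge for each finite segment. Fix $o\in\ell$, and choose $h_\pm$ so that $[h_-o,h_+o]$ is the shortest interval of this form containing the segment. Since $s+c=\partial z$, Definition 7.1(2) holds. The size is at most $2|c/Q_0|$. The weight is at least $|s/Q_0|$ divided by the translation length of $\gamma$.

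For a vertex $y$ of $\Theta$ with gate $x\in V$, put $\widehat U_y=\widehat S(x,y)$.

We claim that a region $hZ_\tau$ meets $\widehat U_y$ only if $h\ell$ passes uniformly close to $x$. Let $\xi$ be a common point. By Lemma 2.1 applied to $Y\cup\Lambda H$ and $Z_\tau$, the ray from $x$ to $\xi$ passes uniformly close to $h\ell$. The line $h\ell$ also passes within $\nu R$ of some $v\in V$. Since $(\xi|v)_x=O(1)$, the claim follows.

The continuum $\beta=\beta(x,y)$ meets the regions only in a finite set $E$ of points $h\gamma^\pm$. We show that $\beta\setminus E$ lies in one component of $\widehat U_y\setminus\bigcup\mathcal R$.

Choose a continuum $J\subset\Omega$ containing $\alpha[0,1]$ and a compact fundamental domain for $\langle\gamma\rangle$ on $\Lambda H\setminus\{\gamma^\pm\}$. For a point $h\gamma^\pm\in E$ and large $j_0$, the set $\bigcup_{j\ge j_0}h\gamma^{\pm j}J$ is connected and lies in $\widehat U_y\setminus\bigcup\mathcal R$. It contains a tail of $h\alpha$ and a punctured neighborhood of $h\gamma^\pm$ in $\beta$. Adding these sets to $\beta\setminus E$ gives a connected set, as required. Let $U_y$ be the component containing it.

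By (S2), short edges satisfy Definition 7.1(4). If $y$ is an end of a segment, the ray of $h\ell$ beyond $y$ stays outside $V^+$. So its endpoint lies in $S(x,y)$, and Definition 7.1(5) holds.

The pattern at $y$ is determined by the vertices, gates and lines within a bounded distance of $y$. The bound does not depend on $\epsilon$, so the family is uniform. ∎

### 7.3 Balancing

To a symmetric family associate its *surplus*. This is the vector, indexed by types, that records the total degree of positive sockets minus the total degree of positive plugs. Surpluses are closed under nonnegative rational combinations. Let $e_\sigma$ be the basis vector of a type $\sigma$.

**Theorem 7.5** (sockets). *Every $e_\sigma$ is a surplus.*

*Proof.* By Proposition 7.2 and Lemma 7.3, there is a finite set $\mathcal S$ of types with the following property. For every type $\sigma$, some vector $e_\sigma-v_\sigma$ is a surplus, where $v_\sigma\ge0$ is supported on $\mathcal S$.

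Let $\tau\in\mathcal S$. By Proposition 7.2 and Lemma 7.4, there are surpluses $e_\tau-u$ with $u\ge0$ arbitrarily small and supported on a fixed finite set. Add $\sum u_\sigma(e_\sigma-v_\sigma)$.

This gives surpluses $e_\tau-Me_\tau$ for all $\tau\in\mathcal S$, where $M$ is a nonnegative rational matrix indexed by $\mathcal S$ with column sums at most $1/2$. The matrix $(1-M)^{-1}=\sum M^j$ is rational and nonnegative. Hence $e_\tau$ is a surplus for every $\tau\in\mathcal S$. Then so is each $v_\sigma$, and so is $e_\sigma$. ∎

## 8 Injective surfaces

**Lemma 8.1.** *Given finitely many pairs $(u,b)$ in $G$ with $u\ne1$, there is $x\in G$ such that each group $\langle u,bx\rangle$ is free of rank two, is quasiconvex, and preserves a component of the complement of its limit set.*

*Proof.* Choose $l$ so that, for every pair, $bl^+$ and $l^-$ lie in distinct $\langle u\rangle$-orbits in $\partial G\setminus\{u^\pm\}$. Choose neighborhoods $D^+$ and $D^-$ of these two points with pairwise disjoint $\langle u\rangle$-translates. Let $\mu$ be a periodic path for $l$, with $b\mu(s)\in D^+$ and $\mu(-s)\in D^-$ for $s\ge s_0$.

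The complement of $u^\pm$ and the two orbits is open and connected. In it, join a point $p$ to $up$, to $b\mu(s_0)$ and to $\mu(-s_0)$. Choose compact neighborhoods $B^\pm\subset D^\pm$ of the two points whose translates miss these paths.

For large $n$, Lemma 3.4 applies to $\langle u\rangle$ and $t=bl^n$. It shows that the chosen paths and the path $b\mu[s_0,n-s_0]$ miss the limit set. So $p$, $up$ and $tp$ lie in one component of its complement. Put $x=l^n$. ∎

**Theorem 8.2** (injective surfaces). *Let $c=\sum r_ig_i$ be a null-homologous chain with $r_i\in\mathbb Q_{>0}$ and $g_i\ne1$. Every relative rational homology class with boundary $c$ has a positive multiple represented by a quasiconvex admissible surface.*

*Proof.* We may assume that the $g_i$ are distinct. A positive multiple of the class is represented by an integral chain $\sum\pm[a|b]$ in the normalized bar complex, with boundary $\sum n_i[g_i]$ and $n_i>0$. For any $x$, the boundary of $[a|b|x]$ shows that $[a|b]$ is homologous to
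$$[b|x]-[ab|x]+[a|bx].$$
By Lemma 8.1, we may therefore assume that for each term $[u|y]$ the group $\langle u,y\rangle$ has the properties stated in that lemma.

Each term is an oriented quasiconvex pair of pants, with cuffs labeled $u$, $y$ and $uy$. Leave $n_i$ positive cuffs labeled $g_i$ unmarked. The remaining cuffs can be paired so that paired cuffs have the same label and opposite signs.

For each pair of pants, the invariant component is a tube around each of its cuffs. Apply Lemma 3.5 to all the remaining cuffs at once, giving each its own index. The pants become blocks with plugs along these cuffs.

Two paired cuffs receive disjoint tubes around the same element. So there is an annulus block with plugs of their two types. Orient it so that each of its plugs has sign opposite to the cuff of the same type. Among the pants and annuli, every type now has equally many positive and negative plugs.

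By Theorem 7.5, we can add a symmetric family to obtain a balanced family. Lemma 3.3 then gives an oriented quasiconvex surface whose boundary covers the unmarked cuffs.

Compute its class relative to all the loops that occur. The annuli and the symmetric family contribute zero, and the pants contribute a positive multiple of the given class. Adding loops is injective on relative $H_2$, so the same equality holds in $H_2(G,\underline g;\mathbb Q)$. ∎

**Corollary 8.3** (homology). *Every class in $H_2(G;\mathbb Q)$ has a positive multiple represented by a closed oriented quasiconvex surface. This remains true if $G$ has torsion.*

*Proof.* Take the empty chain in Theorem 8.2. A cubulated hyperbolic group has a torsion-free subgroup of finite index [A]. That subgroup has the same boundary and surjects on rational homology. ∎

**Remark 8.4.** Let $S$ be a component of one of these surfaces. By (C5), $\pi_1S$ is a retract of a finite index subgroup $G'$. The inclusion of a retract preserves scl and the Gromov–Thurston norm, and the identity map of a hyperbolic surface is extremal [C3]. So $S$ is extremal in $G'$, for its boundary or for its fundamental class.

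**Theorem 8.5** (ubiquity). *Every element of $G$ has a nonzero power in a quasiconvex closed surface subgroup. Every continuum in $\partial G$ is a Hausdorff limit of limit sets of such subgroups.*

*Proof.* Let $O$ be a tube around $\gamma\neq1$. Lemma 3.5, applied to two copies of $(\gamma,O)$, gives an annulus block with both regions in $O$. Take it with both orientations, and balance it using Theorem 7.5. Lemma 3.3 and its proof give a quasiconvex closed surface subgroup that contains a power of $\gamma$ and has limit set in $O\cup\{\gamma^\pm\}$.

Now let $J$ be a continuum, and let $U\supset J$ be a connected open set inside its $\epsilon$-neighborhood. Choose $l$ with $l^\pm\in U$, and a periodic path $\mu$ with $\mu(s)\in U$ for $|s|\ge s_0$. Join $\mu(-s_0)$ to $\mu(s_0)$ by a path in $U\setminus\{l^\pm\}$ that passes within $\epsilon$ of every point of $J$.

For large $n$, this path followed by $\mu[s_0,n-s_0]$ is a period of a path in $U$ that is periodic for $\gamma=l^n$. Make it embedded by Lemma 2.2. If $O\subset U$ is a thin enough tube around it, then every connected subset of $O\cup\{\gamma^\pm\}$ containing $\gamma^\pm$ passes within $2\epsilon$ of every point of $J$. The first paragraph completes the proof. ∎
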